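# Graphical Representations and the Phases of Planar Ising Systems in External Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-replica representation of Chayes, Machta and Redner decides whether an Ising ferromagnet in an external field has more than one Gibbs state. It is shown that on a periodic planar lattice this representation determines all the states. For arbitrary periodic ferromagnetic couplings, an arbitrary periodic field and every positive temperature, each Gibbs state is a mixture of the plus and minus states. This is the Aizenman–Higuchi theorem with no reflection, rotation or spin-flip symmetry. The percolation density is then computed for every pair of states.

## Introduction

A good graphical representation turns questions about phases into questions about percolation. For Ising ferromagnets in external fields, such a representation was found by Chayes, Machta and Redner [CMR]. They placed "light-blue" bonds in the region where two independent replicas disagree, and proved that these bonds percolate if and only if the Gibbs state is not unique. Their theorem does not say how many states there are. It also gives the percolation density only when one replica has plus and the other has minus boundary conditions. In this paper both questions are settled for periodic planar systems.

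Consider the Hamiltonian

$$
\mathcal H=-\sum_{\langle i,j\rangle}J_{i,j}\sigma_i\sigma_j-\sum_i h_i\sigma_i ,\qquad 0\le J_{i,j}<\infty,\quad h_i\in\mathbb R, \tag{1}
$$

at an inverse temperature $0<\beta<\infty$. The sites and bonds are those of a locally finite triangulation $\mathbb L$ of the plane by Euclidean triangles. It is assumed throughout that $\mathbb L$, $(J_{i,j})$ and $(h_i)$ are invariant under a rank-two group of translations, which we identify with $\mathbb Z^2$. The unit cell may be arbitrarily large, and no other symmetry is assumed.

Since couplings may vanish, this covers the square and honeycomb lattices, and any other periodic graph drawn with straight non-crossing bonds. One simply adds bonds of zero strength and, if convenient, uncoupled sites. After the spins of one sublattice are reversed, it also covers periodic antiferromagnets on bipartite graphs of this kind.

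Let $\nu^+$ and $\nu^-$ be the plus and minus states. We will prove that every Gibbs state of (1) has the form

$$
\nu=\lambda\nu^++(1-\lambda)\nu^-,\qquad 0\le\lambda\le1. \tag{2}
$$

For the square lattice in zero field, this is the theorem of Aizenman [A] and Higuchi [H], who built on work of Russo [R]. There are three established routes to results of this type, and none of them reaches (1).

The first uses a spin flip combined with a reflection of the lattice. In this way Georgii and Higuchi [GH] treated the triangular and honeycomb lattices, the antiferromagnet in a uniform field and the hard-core gas. Glazman and Manolescu [GM] adapted the method to random-cluster models, with duality in place of the flip. A general periodic field leaves no such symmetry.

The second route uses Ornstein–Zernike estimates for interfaces [CV, CDIV]. These require a positive surface tension, which to our knowledge has not been derived from non-uniqueness for (1). The third route needs no symmetry but is confined to low temperatures [DS].

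The main difficulty is that, without reflections, nothing obviously bounds the number of infinite interfaces or prevents them from spiraling. We use instead the symmetry that survives in any field, namely the exchange of replicas. It allows an interface to be copied from one replica into a distant part of the other, with a probability that does not decay with the distance. The relation to earlier arguments is discussed in the conclusions section.

## The Light-Blue Representation in Infinite Volume

We use the following standard facts [G, GH].

- Every Gibbs state lies between $\nu^-$ and $\nu^+$ in the FKG order, and is a mixture of extremal states.
- An extremal state is tail trivial, so distant local events are asymptotically independent of any given event. It has the FKG property, also after conditioning on finitely many spins.
- Changing finitely many spins preserves null sets ("finite energy").

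A $+$ *cluster* is a connected component in $\mathbb L$ of the sites with spin $+$, and similarly for $-$. Two results from percolation theory will be needed.

**Uniqueness** [BK]. *In a periodic Gibbs state there is almost surely at most one infinite cluster of each sign.*

**Non-coexistence** ([S]; in this form [DRT, Theorem 1.5]). *On a locally finite, doubly periodic planar graph, no translation invariant bond percolation measure with the FKG property has, almost surely, exactly one infinite cluster and exactly one infinite dual cluster.*

We take the origin at a site. The closed disc of radius $r$ about $y$ is written $B_r(y)$, and $B_r=B_r(0)$. The translate of a set or an event $E$ is written $E+x$.

Let $\nu$ and $\nu'$ be Gibbs states of (1), and let $\sigma$ and $\tau$ be independent with these laws. Independently of the spins and of each other, declare the bonds *active* with probabilities $1-e^{-4\beta J_{i,j}}$. A site is *light* if $\sigma_i\ne\tau_i$. Its *type* is then $(\sigma_i,\tau_i)$, either $+-$ or $-+$.

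A *light-blue bond* is an active bond between two light sites of the same type. These bonds divide the light sites into *light-blue clusters*. Let $I^{+-}$ and $I^{-+}$ be the unions of the infinite light-blue clusters of each type, and let $\mathbb P$ be the joint law.

Parts (a) and (b) below are the infinite volume form of the argument in [CMR]; see also [S, AHP].

**Proposition 1.**

*(a) Fix a finite set of sites. Obtain $(\sigma^*,\tau^*)$ by exchanging $\sigma$ and $\tau$ on every finite light-blue cluster that meets this set. Then $(\sigma^*,\tau^*)$ has the same law as $(\sigma,\tau)$.*

*(b) For every site $i$,*

$$
\tfrac12\big[\langle\sigma_i\rangle_\nu-\langle\sigma_i\rangle_{\nu'}\big]=\mathbb P(i\in I^{+-})-\mathbb P(i\in I^{-+}). \tag{3}
$$

*If $I^{-+}$ is almost surely empty, then $\nu\ge\nu'$ in the FKG order.*

*(c) Let $d<\infty$ and points $y_k\to\infty$ be determined by the spins. Then almost surely infinitely many of the discs $B_d(y_k)$ meet no active bond.*

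*Proof.* Consider the joint law of the spins and the light-blue bonds. Restrict it to the event that the union of the exchanged clusters is a given finite set $C$. The exchange preserves this event.

Given everything else, the weight of the spins in $C$ and of the bonds that touch $C$ is a product of the following factors.

- The field factor at a light site is $1$.
- A bond with exactly one light endpoint has weight $1$.
- A vacant bond with two light endpoints has weight $e^{-2\beta J_{i,j}}$, whether or not the types agree.
- A light-blue bond has weight $e^{2\beta J_{i,j}}-e^{-2\beta J_{i,j}}$, for either type.

No light-blue bond leaves $C$, so the exchange changes none of these factors. Summing over $C$ proves (a).

By (a), finite clusters contribute nothing to the mean of $\sigma_i-\tau_i$, which gives (3). On the given finite set, $\sigma^*=\tau$ outside $I^{+-}\cup I^{-+}$, and $\sigma^*=+$ on $I^{+-}$. If $I^{-+}$ is empty, then $\sigma^*\ge\tau$ on that set. This proves (b).

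For (c), condition on the spins and pass to a subsequence along which no bond meets two of the discs. Each disc meets a bounded number of bonds. Each bond is inactive with probability at least $e^{-4\beta\max J}$, so the Borel–Cantelli lemma applies. ∎

## Interfaces

Extend a spin configuration linearly to each triangle. The zero set of the resulting function consists of disjoint simple polygonal curves, which avoid the sites and cross bonds at their midpoints. Each curve is either closed or tends to infinity in both directions. In the second case we call it a *line*, and we call either half of it a *ray*.

A line is bordered by an infinite $+$ cluster on one side and by an infinite $-$ cluster on the other. We orient it with the $+$ side on the left. Any two distinct infinite clusters are separated by a line.

Changing finitely many spins alters the rays only by bounded pieces. Hence the number $N\in\{0,1,\dots,\infty\}$ of lines is a tail variable, and it is constant in each extremal state. Note also that if $N\ge2$, there are at least three infinite clusters, so two of them have the same sign.

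**Lemma 2.** *Let $\gamma$ be a line and let $b,b'$ be sites on opposite sides of it. Let $P,P'$ be infinite lattice paths from $b,b'$ that avoid $\gamma$, and let $s$ be a lattice path from $b$ to $b'$. Let $A$ be a bounded arc of $\gamma$ that contains $\gamma\cap s$ in its interior. Then every curve joining the two rays that issue from the endpoints of $A$ meets $P\cup s\cup P'$.*

*Proof.* The two rays avoid $P\cup s\cup P'$. So if the statement fails, some curve $Q$ joins the endpoints of $A$ and avoids this set. The closed curve $A\cup Q$ has winding number zero about both $b$ and $b'$, since $P$ and $P'$ join these points to infinity in its complement. However, $s$ misses $Q$ and crosses $A$ an odd number of times. Thus the two winding numbers differ, a contradiction. ∎

The next lemma takes the place of reflection symmetry. Let $R,R'$ be curves that start at the same point and tend to infinity, and let $x\in\mathbb R^2$. Say that $R$ *encounters* $R'+x$ if these two curves intersect, or if $R$ has arbitrarily distant points within distance $2|x|$ of $R'+x$.

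**Lemma 3.** *Let $R,R'$ be independent and identically distributed random curves from a fixed point to infinity. Let $q(R)$ be the conditional probability, given $R$, that $R$ encounters $R'+x$. Then for all $x$ and all $t>0$,*

$$
\operatorname{Prob}\big(q(R)\le t\big)\le12\,t. \tag{4}
$$

*Proof.* We first show that an encounter has probability at least $1/12$, whatever the law of the curves.

Take four independent copies $R_1,\dots,R_4$. For large $n$, stop them at their first points $z_1,\dots,z_4$ on $\partial B_n$. Call two pairs of points on a circle *linked* if they alternate or have a point in common. Among the three pairings of four points, at least one is linked. So $\{z_1,z_2\}$ and $\{z_3,z_4\}$ are linked with probability at least $1/3$. Suppose that this happens.

The stopped curves $R_1,R_2$ together join $z_1$ to $z_2$ in $B_n$. Now take the stopped curves $R_3,R_4$, translate them by $x$, and attach the segments $[z_3,z_3+x]$ and $[z_4,z_4+x]$. Project the result onto $B_n$ by the nearest point map, which moves its points by at most $|x|$. This gives a curve from $z_3$ to $z_4$ in $B_n$, and it must meet the first curve.

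Consequently, for some $i\in\{1,2\}$ and $j\in\{3,4\}$, one of two things happens. Either $R_i$ intersects $R_j+x$, or $R_i$ has a point $y$ with $|y|\ge n-|x|$ within distance $2|x|$ of $R_j+x$. By symmetry this event has probability at least $1/12$ for each of the four pairs $(i,j)$. It decreases with $n$, and its limit is the event of an encounter.

Now apply this bound to the law conditioned on $\mathcal A=\{q\le t\}$. We obtain

$$
\tfrac1{12}\operatorname{Prob}(\mathcal A)^2\le \mathbb E\,[\,q(R);\,R\in\mathcal A\,]\le t\operatorname{Prob}(\mathcal A),
$$

which is (4). ∎

## Absence of Infinite Interfaces

We first rule out a single line, by comparing a state with its translates.

**Proposition 4.** *No extremal Gibbs state has $N=1$.*

*Proof.* Suppose that $\nu$ is such a state, and let $\gamma(\sigma)$ be the line. For a given direction, the event that the forward ray lies in some strip of that direction is a tail event. It can have probability one for at most one direction, and the same holds for the backward ray. Fix a nonzero $x\in\mathbb Z^2$ outside these two possible exceptional directions. Almost surely both rays then leave every strip

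$$
S_n=\{y:\operatorname{dist}(y,\mathbb Rx)<n\}.
$$

*Exit angles.* With its two ends added, the closure of $S_n$ is a topological disc whose boundary is parametrized by the polar angle. Consider a curve tending to infinity, with a continuous determination of the polar angle along its tail. Its *exit angle* is the value at its first exit from $S_n$, or the limiting value if it never exits.

Suppose that two such curves are disjoint and that at least one of them leaves every $S_n$. Then the order of their exit angles is the same for all large $n$. Indeed, after their last visits to a fixed disc about the origin, they form disjoint crosscuts in the universal cover of an annulus. Such crosscuts end in the same order as they start.

Let $\phi_n(\sigma)$ and $\psi_n(\sigma)$ be the exit angles of the backward and forward rays. Choose the determinations measurably, with $\phi_n<\psi_n<\phi_n+2\pi$ for all large $n$. The arc of $\gamma(\sigma)$ between the two exit points cuts $S_n$ in two. The piece on its $-$ side has the boundary arc $(\phi_n,\psi_n)$, and the piece on its $+$ side has the boundary arc $(\psi_n,\phi_n+2\pi)$.

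For two angles $u,v$, let $D_n(u,v)\in[0,\infty]$ be the length of the part of $\partial S_n$ swept out between them. For sequences of angles, write $u\prec v$ if $u_n<v_n$ for all large $n$ and $D_n(u_n,v_n)\to\infty$. This is a strict partial order, and $u\prec u+2\pi$.

*Step 1.* Let $\sigma,\sigma'$ be independent with law $\nu$. We claim that with positive probability

$$
\text{neither}\quad\phi(\sigma)\prec\phi(\sigma')\quad\text{nor}\quad\psi(\sigma')\prec\psi(\sigma). \tag{5}
$$

Put $f(u)=\nu(\phi(\sigma')\prec u)$. The numbers $f(\phi(\sigma)+2\pi j)$, $j\in\mathbb Z$, form a monotone sequence. The set of these numbers is unchanged when finitely many spins are altered. Apply tail triviality to the events that this set meets a given rational interval. It follows that the closure of the set is almost surely deterministic. Being the closure of a monotone sequence, it is countable.

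Thus $f(\phi(\sigma))$ has a discrete law. So does the analogous quantity built from $\psi$. Hence there is an event $\mathcal A$ of positive probability on which both are constant.

For a fixed sequence $v$, let $Z=\{u:u\prec v,\ f(u)=f(v)\}$. If $u\in Z$, then $\{w:w\prec u\}\subset\{w:w\prec v\}$, and these two sets have equal measure under the law of $\phi$. So almost every element of $Z$ precedes $u$. If $Z$ had positive measure, two independent samples from $Z$ would each precede the other, which is impossible.

Therefore $\phi(\sigma)\prec\phi(\sigma')$ has probability zero on $\mathcal A\times\mathcal A$. The same argument applies to $\psi$, and the claim follows.

*Step 2.* Let $\tau$ be the translate of $\sigma'$ by $x$. We claim that on the event (5), the set $I^{-+}$ of the pair $(\sigma,\tau)$ is almost surely empty.

Translation by $x$ preserves each $S_n$. So the exit angles $\tilde\phi_n,\tilde\psi_n$ of $\gamma(\tau)=\gamma(\sigma')+x$ can be determined so that, for large $n$,

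$$
D_n(\tilde\phi_n,\phi_n(\sigma'))=D_n(\tilde\psi_n,\psi_n(\sigma'))=|x|,\qquad \tilde\phi_n<\tilde\psi_n<\tilde\phi_n+2\pi. \tag{6}
$$

Suppose that $\alpha$ is an infinite light-blue path of type $-+$. Since $N=1$, it lies on the $-$ side of $\gamma(\sigma)$ and on the $+$ side of $\gamma(\tau)$. Choose a suitable determination of its exit angles $\chi_n$. By the preservation of order, there is a fixed integer $k$ such that for all large $n$,

$$
\phi_n(\sigma)<\chi_n<\psi_n(\sigma),\qquad \tilde\psi_n+2\pi k<\chi_n<\tilde\phi_n+2\pi(k+1). \tag{7}
$$

If $k\ge0$, then $\tilde\psi_n<\chi_n<\psi_n(\sigma)$. By (5), there are a number $d$ and an infinite set of $n$, both determined by the spins, for which

$$
\psi_n(\sigma')\ge\psi_n(\sigma)\quad\text{or}\quad D_n(\psi_n(\sigma'),\psi_n(\sigma))\le d.
$$

In either case (6) gives $D_n(\tilde\psi_n,\psi_n(\sigma))\le d+|x|$, provided $n$ is large. So for all large $n$ in this set, $\alpha$ passes within distance $d+|x|$ of the exit point of the forward ray of $\sigma$. By Proposition 1(c), almost surely no path of active bonds does this.

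If $k\le-1$, then $\phi_n(\sigma)<\chi_n<\tilde\phi_n$. The same argument applies, using the other half of (5). This proves the claim.

*Step 3.* The event $\{I^{-+}=\emptyset\}$ is a tail event for $\sigma$, $\tau$ and the active bonds. These three fields are independent and each is tail trivial, so the event has probability one. By Proposition 1(b), $\nu$ dominates its translate by $x$. Replacing $x$ by $-x$ gives the opposite inequality. Hence $\nu$ is invariant under two linearly independent translations.

Call a bond open if both of its spins are $+$. This bond process is periodic and has the FKG property. Its infinite clusters are the infinite $+$ clusters. Since $\mathbb L$ is a triangulation, its infinite dual clusters correspond to the infinite $-$ clusters. As $N=1$, there is exactly one of each. This contradicts the non-coexistence theorem. ∎

**Corollary 5.** *In every periodic Gibbs state, $N=0$ almost surely.*

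*Proof.* The uniqueness theorem gives $N\le1$ almost surely. Now decompose the state into extremal states and apply Proposition 4. ∎

We turn to two or more lines, possibly infinitely many. By Corollary 5, such lines would have zero density. We will show that the exchange of clusters forces a positive density.

**Proposition 6.** *No extremal Gibbs state has $N\ge2$.*

*Proof.* Suppose that $\nu$ is such a state. Average its translates over $x\in[-n,n]^2\cap\mathbb Z^2$, and let $\bar\nu$ be a weak limit along a subsequence. Write $\operatorname{Av}$ for the lower limit of the averages over $x$ along this subsequence. Thus $\bar\nu(E)=\operatorname{Av}\nu(E+x)$ for local events $E$.

The measure $\bar\nu$ is a periodic Gibbs state. By Corollary 5, it never has infinite clusters of both signs. Reversing all spins and fields if necessary, we may assume that

$$
\bar\nu(\text{there is no infinite }-\text{ cluster})\ge\tfrac12. \tag{8}
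$$

*Step 1: fixing the local picture.* With positive $\nu$-probability there are two infinite $-$ clusters. To see this, recall that there are almost surely two infinite clusters of the same sign. Suppose that they are $+$ clusters. Take a line that separates them and a lattice path that joins them, and set all spins on the path to $+$. By Lemma 2, the $-$ paths bordering the distant parts of the two rays now lie in different clusters. Finite energy gives the assertion.

There are only countably many choices of the objects below. Hence there are sites $b,b'$, a lattice path $s$ joining them, and an arc $A$ with endpoints $p_1,p_2$, such that the following event $\mathcal S$ has positive probability:

> $b$ and $b'$ belong to infinite $-$ clusters; $A$ is an arc of a line $\gamma(\sigma)$ that separates $b$ from $b'$; and $\gamma(\sigma)\cap s$ lies in the interior of $A$.

On $\mathcal S$, let $R_1(\sigma),R_2(\sigma)$ be the rays that issue from $p_1,p_2$. Put $t=1/100$ and $\varepsilon=t^2/6$. By martingale convergence there is an event $\xi$, which specifies finitely many spins, such that $\nu_\xi=\nu(\,\cdot\mid\xi)$ satisfies

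$$
\nu_\xi(\mathcal S)\ge1-\varepsilon. \tag{9}
$$

Let $\Delta$ consist of $b$, $b'$ and the two endpoints of a bond crossed by $A$. Let $\rho$ exceed the length of every bond, and be so large that $B_\rho$ contains $\Delta$ and $s$.

Let $Y_\rho$ be the local event that both a $+$ path and a $-$ path lead from $\Delta$ to the outside of $B_\rho$. Then

$$
\lim_{\rho\to\infty}\bar\nu(Y_\rho)=0. \tag{10}
$$

Let $F$ be the local event that no $-$ path leads from $B_{3\rho}$ to the outside of $B_{\rho'}$. By (8), we can choose $\rho'=\rho'(\rho)$ so that $\bar\nu(F)\ge0.45$. By tail triviality the conditioning on $\xi$ has no effect at large distances, so

$$
\operatorname{Av}\nu_\xi(F+x)\ge0.45. \tag{11}
$$

*Step 2: forming a barrier.* Fix $x\in\mathbb Z^2$. Let $\sigma,\sigma'$ be independent with law $\nu$, and let $\tau$ be the translate of $\sigma'$ by $x$. Let $G\subset\mathbb R^2$ be the union of two families of bonds:

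- the light-blue bonds of type $+-$;
- the bonds contained in $B_{2\rho}(x)$ with $\tau=-$ at both endpoints.

For $\sigma\in\mathcal S$ and $k=1,2$, define

$$
H_k=\{\,p_k+x\text{ is joined to }\gamma(\sigma)\text{ by a curve that avoids }G\cup(s+x)\,\}.
$$

Fix $\sigma$ and the active bonds. Then $G$ is decreasing in $\tau$, so $H_k$ is an increasing event in $\tau$.

Suppose that $\sigma'\in\mathcal S$ and that $R_k(\sigma)$ encounters $R_k(\sigma')+x$. We claim that $H_k$ then occurs almost surely. The ray $R_k(\sigma')+x$ starts at $p_k+x$ and lies in $\{\tau=0\}$, so it avoids $G$. It also avoids $s+x$. If it intersects $R_k(\sigma)$, we are done.

Otherwise, by Proposition 1(c), there are arbitrarily distant discs of radius $2|x|$ that meet both rays and meet no active bond. A sufficiently distant one is disjoint from $G\cup(s+x)$. A segment inside this disc completes the required curve.

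Let $q_k(\sigma)$ be the function in Lemma 3 for the law of $R_k$ under $\nu_\xi(\,\cdot\mid\mathcal S)$. Condition on $\sigma\in\xi\cap\mathcal S$ and on the active bonds, and draw $\sigma'$ from $\nu_\xi$. By (9) and Fubini's theorem, the conditional probability of $H_k$ is almost surely at least $(1-\varepsilon)q_k(\sigma)$.

If $q_1(\sigma)>t$ and $q_2(\sigma)>t$, then the FKG property of $\nu_\xi$ and (9) show that $H_1\cap H_2\cap\{\sigma'\in\mathcal S\}$ has conditional probability at least

$$
(1-\varepsilon)^2t^2-\varepsilon\ \ge\ t^2/2 .
$$

By Lemma 3, the requirement that both $q_k$ exceed $t$ removes from $\mathcal S$ a set of $\nu_\xi$-measure at most $24t$. Therefore the event

$$
\mathcal G_x=\{\sigma\in\xi\cap\mathcal S\cap(F+x)\}\cap\{\sigma'\in\xi\cap\mathcal S\}\cap H_1\cap H_2
$$

satisfies

$$
\mathbb P(\mathcal G_x)\ \ge\ \nu(\xi)^2\,\big[\nu_\xi(F+x)-\varepsilon-24t\big]\,\frac{t^2}{2}. \tag{12}
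$$

*Step 3: copying the interface.* Apply the exchange of Proposition 1(a), taking as the finite set the sites of $B_{2\rho}(x)$. We claim that $\sigma^*\in Y_\rho+x$ on $\mathcal G_x$.

Since $\sigma\in F+x$, no infinite $-$ cluster of $\sigma$ meets $B_{3\rho}(x)$. So both $I^{-+}$ and $\gamma(\sigma)$ avoid $B_{2\rho}(x)$. The line $\gamma(\sigma)$ also avoids every bond with $\sigma=+$ at both endpoints. Hence it avoids $G\cup(s+x)$.

The curves supplied by $H_1$ and $H_2$, together with an arc of $\gamma(\sigma)$, therefore join $p_1+x$ to $p_2+x$ and avoid $G\cup(s+x)$. Now apply Lemma 2 to the line $\gamma(\sigma')+x$, which is disjoint from $G$. It follows that $b+x$ and $b'+x$ cannot both be connected to infinity in $G$. Say that $b+x$ is not; the other case is identical.

Follow an infinite $-$ path of $\tau$ from $b+x$ up to its first site outside $B_\rho(x)$. This finite path lies in $G$, so none of its sites belongs to $I^{+-}$. None belongs to $I^{-+}$ either. Hence $\sigma^*=\tau=-$ along it.

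Next, follow the $+$ path of $\tau$ that borders $\gamma(\sigma')+x$, from $\Delta+x$ up to its first site outside $B_\rho(x)$. It avoids $I^{+-}$ because $\tau=+$ on it. It avoids $I^{-+}$ because it lies in $B_{2\rho}(x)$. Hence $\sigma^*=\tau=+$ along it. This proves the claim.

Since $\sigma^*$ has law $\nu$, we have $\nu(Y_\rho+x)\ge\mathbb P(\mathcal G_x)$. Averaging over $x$ and using (11) and (12) gives

$$
\bar\nu(Y_\rho)\ \ge\ \nu(\xi)^2\,t^2/10 .
$$

The right side is positive and does not depend on $\rho$. This contradicts (10). ∎

## The Phases and the Order Parameter

As in [CMR], let $\mu_i=\frac12\big[\langle\sigma_i\rangle_{\nu^+}-\langle\sigma_i\rangle_{\nu^-}\big]$ be the magnetization excess. We can now prove the main result.

**Theorem 7.** *Consider the Hamiltonian (1) with arbitrary periodic ferromagnetic couplings and an arbitrary periodic field, at any $0<\beta<\infty$.*

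*(a) In every Gibbs state, almost surely, infinite $+$ and $-$ clusters do not coexist.*

*(b) Every Gibbs state has the form $\lambda\nu^++(1-\lambda)\nu^-$. In particular, all Gibbs states are periodic and at most two are extremal.*

*(c) If two independent replicas are in the states with weights $\lambda$ and $\lambda'$, then for every site $i$,*

$$
\mathbb P(i\in I^{+-})=\lambda(1-\lambda')\,\mu_i,\qquad \mathbb P(i\in I^{-+})=\lambda'(1-\lambda)\,\mu_i. \tag{13}
$$

*Proof.* By Propositions 4 and 6, every extremal state has $N=0$. The same then holds in every Gibbs state, which gives (a).

Let $\nu$ be extremal. By (a) and tail triviality, there is a sign that almost surely has no infinite cluster. Suppose that this sign is $-$, and take $\sigma$ with law $\nu$ and $\tau$ with law $\nu^+$. Then $I^{-+}$ is empty. Proposition 1(b) gives $\nu\ge\nu^+$, so $\nu=\nu^+$. If the sign is $+$, then in the same way $\nu=\nu^-$. The extremal decomposition now gives (b).

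For (c), note that an infinite light-blue cluster requires an infinite $+$ cluster in one replica and an infinite $-$ cluster in the other. If $\nu^+=\nu^-$, the same sign fails to percolate in both replicas, and all terms of (13) vanish.

Suppose that $\nu^+\ne\nu^-$. By the argument for (b), only the $+$ spins percolate in $\nu^+$, and only the $-$ spins percolate in $\nu^-$. So $I^{+-}$ can be nonempty only when $\sigma$ is drawn from $\nu^+$ and $\tau$ from $\nu^-$. This has probability $\lambda(1-\lambda')$. In that case $I^{-+}$ is empty, and (3) gives the value $\mu_i$. The second formula follows by symmetry. ∎

*Remark.* The proof also yields a criterion that involves no duplication. The Gibbs state is non-unique if and only if the $+$ spins percolate in $\nu^+$ and the $-$ spins percolate in $\nu^-$.

Finally we return to the quantity used in [CMR] to define percolation. Let $P_i(\Lambda)$ be the probability that $i$ is joined to the boundary of $\Lambda$ by light-blue bonds, maximized over the boundary spins of the two replicas. Let $P_i(\infty)$ be its limit as $\Lambda\nearrow\mathbb L$. The proof of Theorem 3 in [CMR] gives $\mu_i\le P_i(\infty)\le2\mu_i$.

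**Corollary 8.** *Under the hypotheses of Theorem 7, $P_i(\infty)=\mu_i$.*

*Proof.* Only the upper bound needs proof. Choose maximizing boundary conditions, and pass to a subsequence along which both replicas converge to Gibbs states. The event that $i$ is light-blue connected to distance $m$ is local. So $P_i(\infty)$ is at most the probability of this event in the limiting pair of states. Let $m\to\infty$ and use (13) to obtain

$$
P_i(\infty)\le\big[\lambda(1-\lambda')+\lambda'(1-\lambda)\big]\mu_i\le\mu_i .\qquad∎
$$

## Conclusions

For periodic planar ferromagnets, the light-blue bonds describe the whole set of Gibbs states. If they do not percolate under opposite boundary conditions, there is one state. If they do, there are exactly two pure states, and percolation occurs precisely when the two replicas occupy different ones. The proof makes no assumption on the decay of correlations or the surface tension, so it applies at critical points as well.

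Some of the ingredients come from earlier work. The comparison of an interface with that of an independent translated replica is due to Aizenman [A]. It is also central to [GH], where the FKG inequality is used to force crossings in both half-planes. Proposition 4 follows this plan, with light-blue bonds and a tail argument in place of the half-plane analysis. Non-coexistence without lattice symmetries is due to Sheffield [S].

The new step is Proposition 6, together with Lemma 3. In [GH], reflections are used to reduce the problem to one interface in each half-plane. Here the interfaces are never counted. One of them, taken from each replica, already forms a barrier behind which the replicas can be exchanged.

The setting is narrower than that of the uniqueness criterion in [CMR], and some restriction is necessary: (2) fails on $\mathbb Z^3$ because of the Dobrushin states [D]. The argument does not cover non-planar interactions in two dimensions or hard-core constraints, and it gives no rate of convergence in finite volume.

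## References

[A] M. Aizenman, *Translation invariance and instability of phase coexistence in the two dimensional Ising system*, Commun. Math. Phys. **73** (1980), 83–94.

[AHP] M. Aizenman, M. Harel and R. Peled, *Exponential decay of correlations in the 2D random field Ising model*, J. Stat. Phys. **180** (2020), 304–331.

[BK] R. M. Burton and M. Keane, *Density and uniqueness in percolation*, Commun. Math. Phys. **121** (1989), 501–505.

[CDIV] L. Coquille, H. Duminil-Copin, D. Ioffe and Y. Velenik, *On the Gibbs states of the noncritical Potts model on $\mathbb Z^2$*, Probab. Theory Relat. Fields **158** (2014), 477–512.

[CMR] L. Chayes, J. Machta and O. Redner, *Graphical representations for Ising systems in external fields*, J. Stat. Phys. **93** (1998), 17–32.

[CV] L. Coquille and Y. Velenik, *A finite-volume version of Aizenman–Higuchi theorem for the 2d Ising model*, Probab. Theory Relat. Fields **153** (2012), 25–44.

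[D] R. L. Dobrushin, *Gibbs state describing coexistence of phases for a three-dimensional Ising model*, Theory Probab. Appl. **17** (1972), 582–600.

[DRT] H. Duminil-Copin, A. Raoufi and V. Tassion, *Sharp phase transition for the random-cluster and Potts models via decision trees*, Ann. of Math. **189** (2019), 75–99.

[DS] R. L. Dobrushin and S. B. Shlosman, *The problem of translation invariance of Gibbs states at low temperatures*, Soviet Sci. Rev. C Math. Phys. **5** (1985), 53–195.

[G] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.

[GH] H.-O. Georgii and Y. Higuchi, *Percolation and number of phases in the two-dimensional Ising model*, J. Math. Phys. **41** (2000), 1153–1169.

[GM] A. Glazman and I. Manolescu, *Structure of Gibbs measures for planar FK-percolation and Potts models*, arXiv:2106.02403.

[H] Y. Higuchi, *On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model*, in Random Fields (Esztergom, 1979), North-Holland, 1981, 517–534.

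[R] L. Russo, *The infinite cluster method in the two-dimensional Ising model*, Commun. Math. Phys. **67** (1979), 251–266.

[S] S. Sheffield, *Random Surfaces*, Astérisque **304** (2005).
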